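\documentclass[a4paper,12pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cO}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Choking cycles and a Mumford theorem for the inner metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a normal complex hypersurface of any dimension is smooth if, with its inner metric, it is locally bi-Lipschitz homeomorphic to Euclidean space. More precisely, a singular normal hypersurface which is a homology manifold always carries choking cycles. In particular, no isolated hypersurface singularity of dimension at least two whose link is a homology sphere is metrically conic. In arbitrary embedding dimension we show that a normal space which is locally inner bi-Lipschitz to Euclidean space is smooth in codimension three. We also show that a smooth affine hypersurface bi-Lipschitz to Euclidean space is a hyperplane up to a polynomial automorphism.
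\end{abstract}

\maketitle

\section{Introduction}

On a complex analytic set one can measure distances in the ambient space, which gives the \emph{outer metric}, or along paths in the set, which gives the \emph{inner metric}. Mumford \cite{Mu} proved that a normal surface is smooth at every point with simply connected link. Topology alone cannot do this in higher dimensions, because of Brieskorn's singularities with spherical links \cite{Br}. The outer metric can: a germ which is outer bi-Lipschitz to a ball is smooth \cite{BFLS,Sa}. For the inner metric this fails already for a cuspidal curve, so one has to assume normality, as Mumford did.

What is known for the inner metric comes from the search for obstructions to metric conicalness, which began with surfaces \cite{BF,BNP}. Birbrair, Fernandes, Grandjean and O'Shea \cite{BFGO} introduced \emph{choking horns}, families of small spheres which bound only large chains. With them, and with separating sets in Neumann's appendix, they found Brieskorn singularities homeomorphic but not inner bi-Lipschitz to a ball. Kerner and Mendes found many more, among perturbations of weighted homogeneous complete intersections whose lowest weights are not all equal \cite{KM1}. They also gave a criterion for fast loops in terms of discriminants \cite{KM2}. The closest general result is due to Fernandes and Sampaio \cite{FS}: a germ with homotopy sphere link and no choking cycles is smooth, \emph{provided that its inner and outer metrics are equivalent}. That hypothesis is what lets them work on the tangent cone.

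Call a germ of dimension $n$ \emph{inner regular} if it is bi-Lipschitz homeomorphic to $(\R^{2n},0)$ for the inner metric. We consider two questions:\\
- Is a normal inner regular germ smooth?\\
- Can an exotic sphere, or any other homology sphere, be the link of a metrically conic hypersurface singularity of dimension at least two?\\
As far as we know, both were open in every dimension $n\geq3$, even for isolated hypersurface singularities.

We show that a normal hypersurface which is a homology manifold and has no choking cycles is smooth (Theorem \ref{thm:hyp}). There is no assumption on the equation, the dimension or the singular locus. This answers the first question positively for hypersurfaces and the second negatively (Corollary \ref{cor:hyp}). In any embedding dimension, the singular locus of a normal inner regular germ has codimension at least four (Theorem \ref{thm:codim}), which settles the first question for threefolds. The remaining case of the first question, non-hypersurfaces of dimension at least four, is not settled here. The method also works at infinity, where it proves a metric case of the Abhyankar--Sathaye embedding conjecture (Theorem \ref{thm:affine}).

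The starting point is taken from \cite{BFGO}, where the choking horn of $z_1^2+\dots+z_n^2=w^k$ is the vanishing cycle of a quadric. We observe that \emph{every} vanishing cycle of the normalized specialization to the tangent cone chokes. So an unchoked germ specializes, with no vanishing cycles, to a weighted homogeneous variety. For hypersurfaces we compute this variety with approximate roots, and Smith theory shows that its link is not a homology sphere. For threefolds we use the orbifold Bogomolov--Miyaoka--Yau inequality instead.

\medskip
\noindent Notes: 1- Bi-Lipschitz maps refer to the inner metric and need not be subanalytic.\\
2- Homology has integer coefficients unless we say otherwise. An analytic set of dimension $n$ is a \emph{homology manifold} if all its links have the homology of $S^{2n-1}$. We write $B(b,\rho)$ for an open ball of the ambient space.

\section{Elementary properties of choking cycles}

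We use a scale-free variant of the notions in \cite{BFGO,FS}.

\begin{definition}
An analytic germ $(X,0)$ is \emph{unchoked} if there is $\Lambda\geq1$ such that, for all $b\in X$ near $0$ and all small $\rho$, every cycle of positive dimension in $X\cap B(b,\rho)$ bounds in $X\cap B(b,\Lambda\rho)$. Otherwise we say that it \emph{has choking cycles}.
\end{definition}

The next lemma comes from \cite{BFGO}.

\begin{lemma}\label{lem:diam}
There is $\lambda$ such that the inner diameter of any connected set $Z\subset X$ near $0$ is at most $\lambda$ times its outer diameter. If $X$ is algebraic, this holds for all connected $Z\subset X$.
\end{lemma}

\begin{proof}
A neighbourhood of $0$ in $X$, or all of $X$ in the algebraic case, is a union of finitely many closed sets $P_1,\dots,P_l$ on each of which the inner distance is bounded by a constant times the outer one \cite{Ku,KP}. Since $Z$ is connected, any two of its points are joined by a chain of at most $l$ steps in $Z$, each step staying in one $P_j$.
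\end{proof}

A cycle is a sum of cycles with connected supports. So by the lemma the definition is unchanged if we use inner balls, and being unchoked is a bi-Lipschitz invariant. In particular inner regular germs are unchoked. So are isolated singularities which are \emph{metrically conic}, that is, bi-Lipschitz to the cone over their link. Indeed, a ball in a cone over a compact manifold is either small compared with its distance to the vertex, and then lies in a rescaled chart, or it lies in a ball of comparable radius about the vertex.

\begin{proposition}\label{prop:slice}
Let $X$ be normal, with singular locus of dimension $k\geq0$. At a general point of a $k$-dimensional component of that locus, $X$ is bi-Lipschitz to $S\times\C^k$, where $S$ is a normal isolated singular point of dimension $\dim X-k\geq2$. If $X$ is a hypersurface, is unchoked, or is a homology manifold there, then the same holds for $S$.
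\end{proposition}

\begin{proof}
Let $S$ be the section by a general affine subspace of codimension $k$. It is normal with an isolated singularity by Bertini's theorem, and it is singular because $X$ is. The product structure is Mostowski's theorem that analytic sets are bi-Lipschitz trivial along the strata of a suitable analytic stratification \cite{Mo}. A cycle of $S$ can be filled in the product, and the filling projected to $S$. The local homology of the product is that of $S$, shifted by $2k$.
\end{proof}

Isolated singularities are algebraic \cite{Art}, and the inner Lipschitz geometry does not depend on the embedding. So we may take $S$ to be a germ of an affine variety.

\section{Vanishing cycles choke}\label{sec:spec}

Let $X\subset\C^N$ be a normal affine variety of dimension $n\geq2$ with an isolated singular point at $0$, and let $\m$ be the ideal of $0$. Put $\nu(g)=\lim_j\ord_\m(g^j)/j$. By Rees's theorem, $\nu$ is the minimum of finitely many discrete valuations with rational values, and $\nu(g)\geq k$ if and only if $g$ is integral over $\m^k$, for each integer $k$ \cite[Chapter 10]{HS}. Let $w$ be the least positive integer such that $w\nu$ is integer valued. Set
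$$I_k=\{g\in\C[X]: w\nu(g)\geq k\},\qquad \cX=\Spec\bigoplus_{k\in\Z}I_k\,t^{-k}.$$
This algebra is the normalization of $\C[X][t,\m t^{-w}]$. The coordinates of $\C^N$ divided by $t^w$ therefore give a finite map
$$(x,t)\colon\cX\longrightarrow\C^N\times\C .$$
For $t\neq0$, the map $x$ identifies the fibre $\cX_t$ with the dilated variety $t^{-w}X$. The fibre over $0$ is
$$C=\Spec G,\qquad G=\bigoplus_{k\geq0}I_k/I_{k+1}.$$
It is reduced, because $\nu(g^j)=j\nu(g)$. It is an algebraic counterpart of the inner tangent cone of \cite{BL}.

The grading defines an effective action of $\C^*$ on $C$. The functions $x_i$ have weight $w$, and the vertex $o$ is their only common zero. We write $C^\circ=C\setminus\{o\}$. Since $\nu\geq1$ on $\m$,
\begin{equation}\label{eq:gap}
G_0=\C,\qquad G_k=0\quad\text{for }0<k<w.
\end{equation}

We shall slice $\cX$ as follows. Let $\Sigma$ be a component of the singular locus of $C$, of dimension $j\geq1$. Embed $\cX$ in an affine space, cut it by $j$ general hyperplanes to get $\cX'$, and take $p\in\Sigma\cap\cX'$. By Bertini's theorem $\cX'$ is normal, $C'=C\cap\cX'$ is reduced with an isolated singular point at $p$, and $t\colon\cX'\to\C$ is a smoothing of $(C',p)$. The slice is transversal to a Whitney stratification adapted to $C$. Hence the Milnor fibres of $t$ at $p$ on $\cX'$ and on $\cX$ have the same cohomology \cite[Lemma 4.3.4]{Sc}. We call $(\cX',C',p)$ a \emph{slice along $\Sigma$}.

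\begin{theorem}\label{thm:spec}
Suppose that $(X,0)$ is unchoked. Then:
\begin{enumerate}
\item[1.] the Milnor fibre of $t$ at any point of $C$ has the homology of a point;
\item[2.] $C^\circ$ has the homology of the link of $X$;
\item[3.] $C$ is smooth in codimension one and irreducible, so $\nu$ is a valuation;
\item[4.] if $C$ is a complete intersection, then $C^\circ$ is smooth.
\end{enumerate}
\end{theorem}

\begin{proof}
1. Let $p\in C$ and $q=x(p)$. Choose a neighbourhood $W$ of $p$ which is proper over a neighbourhood of $(q,0)$ and contains no other preimage of that point. Put
$$F(\rho,\tau)=W\cap\{|x-q|<\rho,\ t=\tau\}.$$
For small $\rho$ and $0<|\tau|\ll\rho'<\rho$, the set $F(\rho,\tau)$ is the Milnor fibre, and the inclusion $F(\rho',\tau)\subset F(\rho,\tau)$ is a homotopy equivalence \cite{Le}. On the other hand, $F(\rho,\tau)$ is a union of components of $\tau^{-w}X\cap B(q,\rho)$. Take $\rho'=\rho/(2\Lambda+1)$. As $X$ is unchoked, the inclusion kills all homology in positive degrees. So this homology vanishes.

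Since $\cX$ is normal, the complement of $C$ in a Milnor tube is connected. Thus the monodromy permutes the components of the Milnor fibre transitively. It fixes a component passing near a smooth point of $C$, because $t$ is a submersion there. Hence the fibre is connected.

2. For small $\epsilon$ let
$$U=\{x\neq0,\ t\in\R_{\geq0},\ t^w|x|<\epsilon\}\subset\cX,\qquad U'=U\setminus C,$$
and let $\iota\colon U'\to U$ be the inclusion. The stalks of $R\iota_*\Z$ along $C^\circ$ are the cohomology groups of the Milnor fibres. So $R\iota_*\Z=\Z$, and $U$ and $U'$ have the same cohomology. Now $U'$ is the product of $X\cap B(0,\epsilon)\setminus\{0\}$ with a half-line. The action of $\R_{>0}$ retracts $U$ onto $\{|x|=1,\ 0\leq t^w<\epsilon\}$. This semialgebraic set retracts onto the compact set $C\cap\{|x|=1\}$, which is a deformation retract of $C^\circ$.

3 and 4. Take a slice along a component of the singular locus of dimension $j\geq1$. If $j=n-1$, then $C'$ is a singular reduced curve, and the Milnor fibre of any smoothing has positive first Betti number \cite{BG}. If $C$ is a complete intersection, then $C'$ is a singular isolated complete intersection, and its Milnor number is positive \cite{Lo}. Both conclusions contradict 1.

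Finally, the germ $(\cX,o)$ is irreducible. By Grothendieck's connectedness theorem \cite[XIII, 2.1]{Gr}, its hypersurface $(C,o)$ is not disconnected by a subset of dimension at most $n-2$. All components of $C$ pass through $o$, so $C$ is irreducible. Thus $G$ is a domain, which means that $\nu$ is a valuation.
\end{proof}

Part 2 plays the role that Whyburn's convergence theorem plays in \cite{FS}.

\section{Hypersurface singularities}\label{sec:hyp}

\begin{theorem}\label{thm:hyp}
A normal complex hypersurface germ which is a homology manifold and is unchoked is smooth.
\end{theorem}

We record the consequences first. Both follow from the remarks after Lemma \ref{lem:diam}.

\begin{corollary}\label{cor:hyp}
A normal inner regular hypersurface germ is smooth. An isolated hypersurface singularity of dimension at least two whose link is a homology sphere is not metrically conic.
\end{corollary}

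The proof rests on two propositions. The first computes $G$. It adapts the approximate roots of Abhyankar and Moh \cite{AM1}. Cutkosky, Mourtada and Teissier \cite{CMT} prove results of the same kind for valuations with trivial residue field extension. Our residue field is transcendental, so we give a proof.

\begin{proposition}\label{prop:tower}
Let $(X,0)$ be as in Section \ref{sec:spec}. Suppose that it is a hypersurface singularity and that $\nu$ is a valuation. Then there is a chain of graded rings
$$\C[x_1,\dots,x_n]=R_0\subset R_1\subset\dots\subset R_r=G,\qquad R_i=R_{i-1}[y_i]/(g_i),$$
with $r\geq1$, where $g_i$ is homogeneous and is monic in $y_i$ of degree $m_i\geq2$. The $x_j$ have weight $w$, and the weights $w_i$ of the $y_i$ satisfy $w\leq w_1$ and $m_iw_i<w_{i+1}$.
\end{proposition}

\begin{proof}
The ring $G$ depends only on the completed local ring. So we may work in $\cO_{X,0}=A[z]/(f)$, where $A=\C\{x_1,\dots,x_n\}$ and $f$ is a Weierstrass polynomial whose degree $m\geq2$ is the multiplicity. Let $K$ be the completion of the fraction field of $A$ for the valuation $\ord$. Extend $\ord$ to an algebraic closure $\bar K$.

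Every root $\zeta$ of $f$ has $\ord\zeta\geq1$. Hence the valuation $P\mapsto\ord P(\zeta)$ of $\cO_{X,0}$ is at least $\nu$. The two agree on $A$, and every nonzero element of $\cO_{X,0}$ divides a nonzero element of $A$. Therefore
\begin{equation}\label{eq:root}
\nu(P)=\ord P(\zeta)\quad\text{for every root }\zeta .
\end{equation}
So $\ord$ has only one extension to the fraction field of $\cO_{X,0}$. It follows that $f$ is irreducible over $K$, and the Galois group of $\bar K/K$ permutes its roots transitively, preserving $\ord$.

Fix a root $\zeta$. Let $\delta_1<\dots<\delta_r$ be the values of $\ord(\zeta'-\zeta)$ at the other roots $\zeta'$, and let
$$\Delta_i=\{z\in\bar K:\ord(z-\zeta)\geq\delta_i\}.$$
This disc has $N_i$ disjoint Galois conjugates, each containing $m/N_i$ roots. Here $N_1=1$, and we put $N_{r+1}=m$. The roots in $\Delta_i$ fall into $m_i=N_{i+1}/N_i\geq2$ classes for the relation $\ord(\zeta'-\zeta'')>\delta_i$.

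For a polynomial $P$ let $v_i(P)$ be the minimum of $\ord P$ on $\Delta_i$. This is a valuation. Rescale $\Delta_i$ to the unit disc and divide $P$ by a constant of order $v_i(P)$. We get a nonzero \emph{reduction} of $P$ over the residue field, whose degree is the number of roots of $P$ in $\Delta_i$. If $P\in K[z]$, it has equally many roots in each conjugate disc. This gives three facts.

\smallskip
(a) If $\deg P<N_i$, the reduction is constant.

(b) If $\deg P<N_{i+1}$, the reduction has degree less than $m_i$, so it is nonzero at the class of some root of $f$. By \eqref{eq:root}, $v_i(P)=\nu(P)$ for such $P\in A[z]$.

(c) Call $y\in K[z]$ \emph{central} if it is monic of degree $N_i$ and has a root in $\Delta_i$. Its reduction is then linear. In an expansion $P=\sum c_ly^l$ with $\deg c_l<N_i$, the terms have reductions of distinct degrees. So $v_i(P)=\min_l v_i(c_ly^l)$, and the largest $l$ attaining the minimum is the number of roots of $P$ in $\Delta_i$.

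\smallskip
\noindent{\tt Claim.} For each $i$ there is a central polynomial $y_i$ with coefficients in $A$.

The barycentre of the roots of $f$ in $\Delta_i$ lies in $\Delta_i$ and has $N_i$ conjugates. Its minimal polynomial $y$ is central. Put $k=m/N_i$ and expand $f=y^k+c_1y^{k-1}+\dots+c_k$. Since $f$ has $k$ roots in $\Delta_i$, (c) gives $v_i(c_1)\geq v_i(y)$. By (a), $y'=y+c_1/k$ is again central. If $c_1\neq0$, then $\deg(f-y'^k)<\deg c_1+(k-1)N_i$, so replacing $y$ by $y'$ lowers the degree of $c_1$. After finitely many steps $c_1=0$, that is, $\deg(f-y^k)<m-N_i$. This condition expresses the coefficients of $y$ as rational polynomials in those of $f$. The claim follows.

\smallskip
The monomials $y^a=y_1^{a_1}\cdots y_r^{a_r}$ with $0\leq a_i<m_i$ are monic of degrees $0,\dots,m-1$. So they form an $A$-basis of $\cO_{X,0}$. By (b), (c) and induction on $i$,
$$\nu\Big(\sum c_ay^a\Big)=\min_a\big(\ord c_a+\nu(y^a)\big)\qquad(c_a\in A).$$
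Hence their initial forms are a basis of $G$ over $\C[x]$. We use the same letters for the initial forms.

Let $R_i$ be the $\C[x]$-span of the basis monomials in $y_1,\dots,y_i$. It is spanned by the initial forms of the polynomials of degree less than $N_{i+1}$. If $i<r$ and $P,P'$ are two such polynomials, write $PP'=c_0+c_1y_{i+1}$ with $\deg c_0,\deg c_1<N_{i+1}$. The product has no root in $\Delta_{i+1}$. So $\nu(c_1y_{i+1})>\nu(c_0)$ by (b) and (c), and $PP'$ has the initial form of $c_0$. Thus $R_i$ is a ring. It is free over $R_{i-1}$ with basis $1,y_i,\dots,y_i^{m_i-1}$, which gives the presentation.

We have $y_1\in\m$, so $w_1\geq w$. The polynomial $y_{i+1}$ has $m_i$ roots in $\Delta_i$, so $v_i(y_{i+1})=m_i\nu(y_i)$ by (c) and (b). One of these roots lies in $\Delta_{i+1}$, so $\ord y_{i+1}(\zeta)>v_i(y_{i+1})$. Hence $w_{i+1}>m_iw_i$.
\end{proof}

\begin{proposition}\label{prop:notsphere}
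Let $G$ be a domain with the structure given in Proposition \ref{prop:tower}, with $n\geq2$ and $\gcd(w,w_1,\dots,w_r)=1$. If $C^\circ$ is smooth, it does not have the homology of $S^{2n-1}$.
\end{proposition}

\begin{proof}
Suppose that it does. Write $y=y_r$ and $M=m_r$, and let $Y$ be $\Spec R_{r-1}$ minus its vertex. Since $C^\circ\to Y$ is flat and surjective, $Y$ is smooth. Let $e=\gcd(w,w_1,\dots,w_{r-1})$, which is prime to $w_r$. The constant term $c$ of $g_r$ is nonzero, because $G$ is a domain, and it has weight $Mw_r$. So $e$ divides $M$.

The weights of the basis monomials of $R_{r-1}$ are at most
$$\sum_{i<r}(m_i-1)w_i\leq w_r-w_1\leq w_r-w.$$
Since $R_{r-1}$ is a domain, their residues modulo $w$ form a group, which consists of all multiples of $e$. So each multiple $k\geq w_r$ of $e$ is the weight of a monomial $x_1^\alpha y^a\in R_{r-1}$ with $\alpha w\geq k-w_r+w$.

Taking $k=ew_r$ we get a nonzero $b\in R_{r-1}$ of weight $ew_r$. Taking $k=Mw_r$ we get $\alpha\geq3$, unless $M=2$ and $w_r=w$. In that exceptional case $r=w=1$ and $C$ is a nondegenerate quadric cone. Its link is the Stiefel manifold of $2$-frames in $\R^{n+1}$, which has $H_{n-1}\neq0$. So we may assume that there is a nonzero $\sigma\in R_{r-1}$ of weight $Mw_r-3w$.

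We now choose an affine space $\mathcal P$ of homogeneous equations, one of which has a smooth zero scheme with the rational homology of a sphere.

\smallskip
\emph{If $M\geq2e$}, let $\mathcal P$ consist of the homogeneous monic polynomials of degree $M$ in $y$ over $R_{r-1}$, regarded as functions on $Y\times\C$. It contains $g_r$, whose zero scheme is $C^\circ$.

\emph{If $M=e$}, then $g_r=y^e+c$, and $e\geq2$. Let $\ell$ be a prime factor of $e$. The fixed set of the group $\mu_\ell\subset\C^*$ in $C^\circ$ is $\{c=0\}\subset Y$. This scheme is smooth because $C^\circ$ is. By Smith's theorem, the fixed set of a group of order $\ell$ in a mod $\ell$ homology sphere is a mod $\ell$ homology sphere \cite[III.5]{Bre}. We apply this to the compact manifold $C\cap\{|x|=1\}$ and find that $\{c=0\}$ has the rational homology of a sphere. Let $\mathcal P$ consist of the elements of $R_{r-1}$ of weight $Mw_r$, regarded as functions on $Y$.

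\smallskip
In both cases the zero sets, cut by $|x|=1$, form a proper family over $\mathcal P$. The equations with smooth zero scheme form a nonempty Zariski open set, and their zero sets are diffeomorphic by Ehresmann's theorem. By the rational Gysin sequence, the quotient $V$ of any of them by $\C^*$ has all its Betti numbers at most one.

Choose a general point $p\in Y$. Then $b(p)\sigma(p)\neq0$, the stabilizer of $p$ is $\mu_e$, and the finite map $Y/\C^*\to\PP^{n-1}$ given by $x$ is \'etale at $[p]$. After a linear change of the $x_j$, the image of $p$ is $[1:0:\dots:0]$. Put $q=x_2^3+x_1(x_3^2+\dots+x_n^2)$, and consider the member of $\mathcal P$ given by
$$y^{M-2e}(y^e-b)^2+\sigma q\quad\text{if }M\geq2e,\qquad\qquad\sigma q\quad\text{if }M=e.$$
The functions $u_j=x_j/x_1$ for $j\geq2$, together with $u=y^e/b-1$ in the first case, are local coordinates on the quotient of the ambient space by $\C^*$. After division by $\sigma x_1^3$ the equation reads
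$$u_2^3+u_3^2+\dots+u_n^2,$$
plus a unit times $u^2$ in the first case. This is a singularity of type $A_2$.

For a nearby member with smooth zero scheme, $V$ therefore contains the Milnor fibre of $A_2$ as an open subset. The intersection form of that fibre is nondegenerate of rank two. Since $V$ is a compact oriented rational homology manifold, its middle Betti number is at least two. (If $\dim V=0$, the Milnor fibre consists of three points, and the conclusion is the same.) This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hyp}]
Suppose that the germ is singular. By Proposition \ref{prop:slice} we may assume that the singularity is isolated. By part 3 of Theorem \ref{thm:spec}, $\nu$ is a valuation, so Proposition \ref{prop:tower} applies and $C$ is a complete intersection. By parts 4 and 2, $C^\circ$ is smooth and has the homology of $S^{2n-1}$. This contradicts Proposition \ref{prop:notsphere}.
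\end{proof}

\section{Singularities of small codimension}

\begin{theorem}\label{thm:codim}
The singular locus of a normal inner regular complex analytic germ has codimension at least four. In particular, a normal inner regular threefold is smooth.
\end{theorem}

Suppose not. By Proposition \ref{prop:slice} there is a normal isolated singular point $(X,0)$ of dimension $n\in\{2,3\}$ and a bi-Lipschitz homeomorphism
$$\phi\colon(\R^d,0)\to(X\times\C^k,0),\qquad d=2n+2k.$$
The germ $X$ is unchoked, and its link is a homology sphere.

We use an argument of Siebenmann and Sullivan \cite{SS}. Removing a closed set of Hausdorff dimension at most $d-4$ from a simply connected open subset of $\R^d$ leaves it simply connected. Indeed, almost every small translate of a piecewise linear disc misses that set. Applied to $\phi^{-1}(\{0\}\times\C^k)$, this shows that the link of $X$ is simply connected. So $n=2$ is excluded by Mumford's theorem. From now on $n=3$, and we use the notation of Section \ref{sec:spec}.

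\begin{lemma}\label{lem:pi1}
If $U\subset C$ is open and simply connected, and $\Sigma\subset C$ is a subvariety of dimension at most one, then $U\setminus\Sigma$ is simply connected.
\end{lemma}

\begin{proof}
We rescale $\phi$ as in \cite{Sa}, but take the limit in $\cX$. For $t>0$ put $\psi_t(u)=t^{-w}\phi(t^wu)\in\cX_t\times\C^k$, and write $\pi$ for the map $(x,\mathrm{id})$ on $\cX\times\C^k$. By Lemma \ref{lem:diam} there is a constant $\lambda$ such that the following hold on any given bounded set once $t$ is small. The map $\pi\circ\psi_t$ is $\lambda$-Lipschitz, we have $|u|\leq\lambda|\pi\psi_t(u)|$, and
\begin{equation}\label{eq:colip}
|u-u'|\leq\lambda\diam\pi(Z)
\end{equation}
whenever $Z\subset\cX_t\times\C^k$ is connected and contains $\psi_t(u)$ and $\psi_t(u')$.

Since $(x,t)$ is finite, connected sets with small image are locally uniformly small. So the $\psi_t$ are locally equicontinuous, and along a sequence $t\to0$ they converge to a proper continuous map $\psi\colon\R^d\to C\times\C^k$. It is onto, because every point of $C$ is a limit of points of the $\cX_t$.

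Inequality \eqref{eq:colip} holds for $\psi$ when $Z$ is a path in $C\times\C^k$. To see this, cover $Z$ by a finite chain of small Milnor neighbourhoods. By Theorem \ref{thm:spec} each meets $\cX_t\times\C^k$ in a connected set, and consecutive sets overlap when $t$ is small. We apply \eqref{eq:colip} to their union and pass to the limit.

Taking constant paths shows that $\psi$ is injective, hence a homeomorphism. Taking segments in charts shows that $\psi^{-1}$ is locally Lipschitz on each smooth stratum of $\Sigma\times\C^k$. So $\psi^{-1}(\Sigma\times\C^k)$ has Hausdorff dimension at most $d-4$, and the argument above applies to $\psi^{-1}(U\times\C^k)$.
\end{proof}

\begin{lemma}\label{lem:smooth}
The variety $C^\circ$ is smooth and simply connected.
\end{lemma}

\begin{proof}
The cone $C$ is contractible, so $C^\circ$ is simply connected by Lemma \ref{lem:pi1}. If it is singular, then by Theorem \ref{thm:spec} the singular locus of $C$ has a component $\Sigma$ of dimension one. Take a slice $(\cX',C',p)$ along $\Sigma$. Near $p$, the pair $(C,\Sigma)$ is homeomorphic to the product of $(C',p)$ with a disc. By Lemma \ref{lem:pi1} the link of $C'$ is simply connected. So the normalization of $C'$ has one point over $p$, and it is smooth there by Mumford's theorem. It remains to see that $C'$ is normal at $p$, for which we follow Elkik \cite{El}.

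Let $\beta\colon\widetilde\cX\to\cX'$ be a resolution on which the strict transform $\widetilde C$ of $C'$ is smooth. By Grauert--Riemenschneider vanishing, the residue map $\beta_*\omega_{\widetilde\cX}(\widetilde C)\to\beta_*\omega_{\widetilde C}$ is onto. So near $p$ there is a section $\Omega$ of the first sheaf whose residue generates the canonical sheaf of the normalization of $C'$.

The form $t\Omega$ is regular on $\widetilde\cX$ and has no zero on $C'\setminus\{p\}$ near $p$. If its zero divisor in $\cX'$ passed through $p$, it would meet the Cartier divisor $C'$ in a curve through $p$. Hence $t\Omega$ generates $\omega_{\cX'}$ at $p$, and $\cX'$ is canonical there. Canonical singularities are Cohen--Macaulay \cite[5.22]{KoM}. So $C'$ is a Cohen--Macaulay surface with an isolated singularity, hence normal, hence smooth at $p$. This contradicts the choice of $p$.
\end{proof}

Thus $C^\circ$ is a simply connected manifold with the homology of $S^5$. We next describe the normal projective surface $E=C^\circ/\C^*$. The facts (i) and (ii) below belong to the theory of Seifert bundles over rational homology planes, see Koll\'ar \cite{Ko}.

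Locally $E$ is the quotient of $\C^2$ by a diagonal cyclic group. Let $D_i$ be the curves of $E$ over which the general stabilizer $\mu_{a_i}$ is nontrivial. Locally they are images of coordinate axes, so at most two of them pass through any point. By Demazure's construction \cite{De}, the sheaf of functions of weight $l$ on $C^\circ$ is $\cO_E(\lfloor lD\rfloor)$ for an ample $\mathbb Q$-divisor $D$. The coefficient of $D_i$ in $D$ has denominator $a_i$, and the other coefficients are integers. Since the $x_j$ have no common zero, $H=wD$ is an ample Cartier divisor without base points. Put $\bar G_l=H^0(E,\lfloor lD\rfloor)\supset G_l$.

\smallskip
(i) By the Gysin sequence $E$ has the rational cohomology of $\PP^2$. Its singularities are rational, so $H^1(\cO_E)=H^2(\cO_E)=0$, $\mathrm{Pic}(E)=H^2(E)$ and $\mathrm{Cl}(E)=H_2(E)$. The smooth part $E^0$ is simply connected, because its preimage in $C^\circ$ is and the fibres are connected. Hence $\mathrm{Cl}(E)=H^2(E^0)$ is infinite cyclic. Let $L$ be its ample generator.

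Let $r_p$ be the order of the local fundamental group at a singular point $p$, and put $s=\prod r_p$. As $H^3(E)=H_1(E^0)=0$, the sequence of the pair $(E,E^0)$ gives $\mathrm{Cl}(E)/\mathrm{Pic}(E)=\bigoplus\Z/r_p$. So the $r_p$ are pairwise coprime, and $sL$ generates $\mathrm{Pic}(E)$. By universal coefficients, $L^2=1/s$. Write
$$K_E\sim\kappa L,\qquad H\sim hL,\qquad D_i\sim d_iL .$$
Then $s$ divides $h$. Since $H^0(K_E)=0$, we have $\kappa\neq0$ and $\kappa\neq h$.

\smallskip
(ii) Let $\ell$ be a prime factor of $a_i$. The fixed set of $\mu_\ell$ in $C^\circ$ is smooth, and by Smith's theorem it has the mod $\ell$ homology of a sphere. So it is exactly the preimage of $D_i$. Hence $D_i$ is a smooth rational curve, and the $a_i$ are pairwise coprime.

Put $a=\prod a_i$ and write $aD\sim cL$. Over $E^0$, the quotient $C^\circ/\mu_a$ is a $\C^*$-bundle with fundamental group $\Z/c$. It is also the quotient of a simply connected space by a group generated by elements with fixed points, so it is simply connected \cite{Ar}. Thus $aD\sim L$ and $w=ah$.

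\smallskip
(iii) By Kawamata--Viehweg vanishing and Serre duality, $H^1(E,jL)=0$ unless $0<j<\kappa$, and $H^2(E,jL)=0$ for $j>\kappa$. Restricting to a general curve in $|H|$, which is smooth and avoids the singular points, we get
\begin{equation}\label{eq:RR}
\chi(jL)-\chi\big((j-h)L\big)=\frac hs\Big(j-\frac{h+\kappa}2\Big).
\end{equation}

\smallskip
(iv) If $H^1(E,\lfloor lD\rfloor)=0$ for all $l>l_0$, then $G_{l_0}=\bar G_{l_0}$. Indeed, the quotient $(\cX\setminus\{x=0\})/\C^*$ is the normalized blow-up of $\m$. Let $\mathcal I_l$ be the sheaf of functions of weight $l$ on it. Then $H^0(\mathcal I_l)=I_l$, and multiplication by $t$ gives
$$0\to\mathcal I_{l+1}\to\mathcal I_l\to\cO_E(\lfloor lD\rfloor)\to0.$$
The sheaf $\mathcal I_w$ is invertible and ample over $X$, and $\mathcal I_{l+w}=\mathcal I_l\otimes\mathcal I_w$. So $H^1(\mathcal I_l)=0$ for large $l$, and by descending induction for $l=l_0+1$.

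\begin{proof}[Proof of Theorem \ref{thm:codim}]
The gap \eqref{eq:gap} bounds $h$ as follows.

\smallskip
\noindent{\tt Claim.} If $h\geq2$, then either $h\leq\kappa+2$, or $\kappa>0$ and $h<\kappa+\sum d_i$.

Suppose that $h\geq\kappa+3$. We have $\chi(-L)=\dim H^2(-L)\geq0$. So \eqref{eq:RR} with $j=h-1$ gives $H^0((h-1)L)\neq0$. Thus $\bar G_{l_0}\neq0$ for $l_0=a(h-1)$, while $G_{l_0}=0$ by \eqref{eq:gap}. By (iii) and (iv) there is $l>l_0$ with $\lfloor lD\rfloor\sim jL$ and $0<j\leq\kappa-1$. Since $j>h-1-\sum d_i$, the claim follows.

\smallskip
\emph{The case $\kappa<0$.} The claim forces $h=1$. Then $s=1$ and $H^2=1$, so $|H|$ defines a finite birational map onto $\PP^2$, and $E=\PP^2$. By (iii) and (iv), $G_l=\bar G_l$ for all $l$.

Suppose that there is a curve $D_1$. It is a line or a conic, so $d_1\leq2\leq a_1$. Choose $l$ such that the fractional part of $lD$ is $D_1/a_1$, and adjust it by a multiple of $a$ so that $\lfloor lD\rfloor\sim0$. Then $G_l\neq0$ and $l/a=d_1/a_1\leq1$. Also $l\neq a$, since $aD$ is integral. As $w=a$, this contradicts \eqref{eq:gap}.

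So $a=w=1$ and $G$ is a polynomial ring in three variables. Lifts of these variables generate $\m$ at $0$. Hence $X$ is smooth, a contradiction.

\smallskip
\emph{The case $\kappa>0$.} The orbifold Bogomolov--Miyaoka--Yau inequality \cite{KNS} states that
\begin{equation}\label{eq:BMY}
\frac{\kappa^2}{s}=K_E^2\leq3\varepsilon,\qquad\text{where }\varepsilon=3-\sum_p\Big(1-\frac1{r_p}\Big).
\end{equation}
If $E$ were smooth, Noether's formula would give $K_E^2=9$. Then $E$ would be a ball quotient \cite{Y}, which is not simply connected. So $h\geq s\geq2$. Since $\varepsilon>0$ and the $r_p$ are pairwise coprime, $E$ has at most four singular points.

Suppose that there is a curve $D_i$. By adjunction,
$$0<\frac{d_i(d_i+\kappa)}s=-2+\sum_{p\in D_i}\Big(1-\frac1{r_p}\Big)\leq1-\varepsilon .$$
So each $D_i$ contains at least three singular points. It follows that $s\geq30$ and that there are at most two curves $D_i$. Moreover
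$$(\kappa+2d_i)^2=\kappa^2+4d_i(d_i+\kappa)\leq(4-\varepsilon)s<4s .$$
So both $\kappa+2$ and $\kappa+\sum d_i$ are less than $2\sqrt s$. But $2\sqrt s<s\leq h$, which contradicts the claim.

Hence there are no curves $D_i$, and $h\leq\kappa+2$. As $\varepsilon\leq2+1/s$, inequality \eqref{eq:BMY} gives $\kappa^2\leq6s+3$. If $s\leq4$, there is one singular point, and Noether's formula on the minimal resolution computes $\kappa^2=sK_E^2$:
$$\begin{array}{c|ccccc}
\text{singularity}&A_1&A_2&\frac13(1,1)&A_3&\frac14(1,1)\\ \hline
\kappa^2&16&21&25&24&36\\
6s+3&15&21&21&27&27
\end{array}$$
In no column is $\kappa^2$ a square within the bound. So $s\geq5$. Then $6s+3<(s+1)^2$, and $\kappa\leq s$. From $s\mid h$ and $h\leq s+2$ we get $h=s$, and $\kappa<h$ because $\kappa\neq h$. Now (iii) gives
$$\dim H^0(E,H)=1+\frac{h(h-\kappa)}{2s}\leq2 .$$
An ample divisor without base points on a surface has at least three independent sections. This contradiction ends the proof.
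\end{proof}

\section{Affine hypersurfaces}

The Abhyankar--Sathaye conjecture predicts that a hypersurface of $\C^{n+1}$ isomorphic to $\C^n$ is a hyperplane up to a polynomial automorphism. For $n=1$ this is the theorem of Abhyankar, Moh and Suzuki \cite{AM2,Su}. We obtain the same conclusion from a metric hypothesis, without assuming that the hypersurface is isomorphic to $\C^n$.

\begin{theorem}\label{thm:affine}
Let $X\subset\C^{n+1}$, $n\geq2$, be a smooth algebraic hypersurface which is bi-Lipschitz homeomorphic to $\R^{2n}$ for its inner metric. Then a polynomial automorphism of $\C^{n+1}$ maps $X$ onto a hyperplane.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:diam} there is $\Lambda$ such that cycles of positive dimension in $X\cap B(b,\rho)$ bound in $X\cap B(b,\Lambda\rho)$, for all $b\in X$ and all $\rho$. Let $f$ be the irreducible equation of $X$, of degree $m$. We may assume that $m\geq2$ and that $f$ is monic of degree $m$ in $z$ over $A=\C[x_1,\dots,x_n]$.

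Use the valuation $\ord=-\deg$ on $A$, and define $\nu(P)=\min_\zeta\ord P(\zeta)$, where $\zeta$ runs over the roots of $f$ in $\bar K$. Thus $-\nu(P)$ is the order of growth of $P$ on $X$. Define $w$, $I_k$ and $\cX$ by the formulas of Section \ref{sec:spec}. The characteristic polynomial of an element of $I_k$ shows that $\cX$ is finite over $\Spec\C[t,t^wx]$. It is normal, its fibres for $t\neq0$ are the varieties $t^wX$, and $C=\Spec G$ is reduced. Now $G$ is graded in degrees at most zero, and $G_0=\C$ because bounded regular functions on $X$ are constant.

The proofs of parts 1, 3 and 4 of Theorem \ref{thm:spec} use only these properties and the filling condition, so they apply. In particular $\nu$ is a valuation, and \eqref{eq:root} follows as before. The rest of the proof of Proposition \ref{prop:tower}, up to its last paragraph, uses only \eqref{eq:root}. So $G=R_{r-1}[y_r]/(g_r)$ is a complete intersection, and $C^\circ$ is smooth. The fibres $\cX_t$ are now smooth everywhere, so $t$ is a smoothing of $(C,o)$ with Milnor number zero. Hence $C$ is smooth at $o$, and $G$ is generated by $n$ homogeneous elements.

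Filter $\C[x,z]$ by the valuation $v_r$. By (b) and (c) in the proof of Proposition \ref{prop:tower}, the graded ring is the polynomial ring $R_{r-1}[y_r]$. The initial form of $f$ is monic of degree $m_r$ in $y_r$ and vanishes in $G$, so it is $g_r$. The graded ring is therefore generated by $g_r$ and $n$ further homogeneous elements. Lift these to polynomials $f_1,\dots,f_n$. By induction on the nonnegative integer $-wv_r$, the polynomials $f_1,\dots,f_n,f$ generate $\C[x,z]$. So they define the required automorphism.
\end{proof}

\section{Further comments}

None of the hypotheses of Theorem \ref{thm:hyp} can be dropped. The product of a cuspidal curve with $\C^{n-1}$ is inner regular but not normal. Brieskorn's examples are normal topological manifolds. An ordinary double point of even dimension is unchoked and is a \emph{rational} homology manifold.

Theorem \ref{thm:spec} holds in every dimension and codimension, but two steps are missing for a complete answer to the first question. One has to show that $C^\circ$ is smooth, and then that \eqref{eq:gap} is impossible for a singular cone whose link is a homotopy sphere. When $\C^*$ acts freely on $C^\circ$, the quotient is a projective manifold with the integral cohomology ring of $\PP^{n-1}$. So the second step leads to the recognition problems for projective space raised by Fujita \cite{Fu}. The case of complete intersections may be more accessible.

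\end{document}
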